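\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{fact}[subsection]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\makeatletter
\let\c@equation\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newcommand{\xra}[1]{\xrightarrow{#1}}
\newcommand{\lra}[1]{\langle{#1}\rangle}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Fib}{\operatorname{Fib}}
\newcommand{\Free}{\operatorname{Free}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Tot}{\operatorname{Tot}}
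\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\Ss}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\Fp}{\mathbb F_{p}}
\newcommand{\tF}{\widetilde{\mathbb F}_{p}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pis}{\pi_{\ast}}

\title[Rigidity of primary homotopy operations]
{Rigidity of the primary homotopy operations\\
with an application to Lie models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\infty$-category of wedges of spheres is determined by its
homotopy category and its Whitehead products, so that the primary homotopy
operations determine the higher ones. The reason is that the Hilton-Milnor
splitting forces the homotopy groups of spheres to appear as direct summands.
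We deduce that Quillen's functor from spaces to Lie algebras has no analogue
over a connective ring spectrum which is not rational.
\end{abstract}

\maketitle

\section{Introduction}
\label{ci}

A primary homotopy operation is a homotopy class of maps between finite wedges
of spheres. These classes form a category $\Pi$, and a $\Pi$-algebra is a graded
group on which they act. A higher homotopy operation, such as a Toda bracket,
is an obstruction to lifting a diagram in $\Pi$ to the $\infty$-category $\W$ of
finite wedges of spheres. In \cite{Bl}, Blanc uses simplicial resolutions by
spheres to reduce the recognition of loop spaces to a lifting problem of this
kind. The realization of $\Pi$-algebras by spaces is governed by the same
structure: see \cite{BDG,Ps,BP}.

In all this work the passage from $\Pi$ to $\W$ is additional information,
supplied by topology. Our aim is to prove that it involves no choice.
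Recall that an object $X$ in a pointed $\infty$-category (or model category)
which is a cogroup up to homotopy gives rise to homotopy groups
$[\Sigma^{n-1}X,-]$, equipped with Whitehead products (\S\ref{dcirc}).

\begin{TA}
Let $X$ be an object in a pointed $\infty$-category with finite colimits, and
let $\W_{X}$ be the full subcategory of finite wedges of the objects
$\Sigma^{n-1}X$ $(n\geq1)$. Suppose that $\Pi$ is isomorphic to the homotopy
category of $\W_{X}$, by an isomorphism which takes $S^{n}$ to $\Sigma^{n-1}X$
and preserves wedges and Whitehead products. Then $\W_{X}$ is equivalent to
$\W$ as an $\infty$-category.
\end{TA}

The same holds after localization, and there is a version which involves only
spheres of large dimension (Theorem \ref{trig}). If resolutions by spheres
converge, one recovers the whole homotopy theory of spaces
(Corollary \ref{crec}).

The model for such a statement is Schwede's rigidity theorem for the stable
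homotopy category \cite{Sc}. That theorem assumes an equivalence of triangulated
categories, so that mapping cones and Toda brackets are given in advance. Here
they are not given. In fact, the stable analogue of Theorem A is false
(\S\ref{rsharp}). The unstable input which replaces the triangulation is the
Hilton-Milnor splitting (\S\ref{dhm}):

\begin{TB}
Let $N\geq 2$, and let $F$ be a colimit-preserving functor from pointed
$(N-1)$-connected spaces to a pointed presentable $\infty$-category, with
$FS^{N}$ compact and with right adjoint $U$. Suppose that $F$ preserves the
Hilton-Milnor splitting, and that each map $S^{n}\to UFS^{n}$ is non-zero in
reduced mod $p$ homology. Then for every finite wedge $W$ of spheres of
dimensions $\geq N$, the completion $\Omega W\to(\Omega W)^{\wedge}_{p}$ factors
through $\Omega UFW$.

In particular, $F$ maps the $p$-torsion of $\pi_{q}S^{n}$ isomorphically onto a
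direct summand of $[FS^{q},FS^{n}]$.
\end{TB}

Thus a hypothesis about Whitehead products alone protects every torsion element
in the homotopy groups of spheres. Note that $F$ is not assumed to preserve
products or loop spaces.

As an application we consider Lie models. Quillen's functor \cite{Q} takes
spheres to free Lie algebras over $\Q$, and Whitehead products to brackets.
Dwyer's tame theory \cite{D2} extends it by inverting more primes as the degree
grows, and Heuts \cite{He1} models $v_{n}$-periodic spaces by spectral Lie
algebras. One might hope at least for a comparison functor at a fixed prime, in
all degrees, by working over the sphere spectrum or with highly connected
spaces. There is none:

\begin{TC}
Let $k$ be a connective commutative ring spectrum, and let $N\geq 2$. There is a
colimit-preserving functor from pointed $(N-1)$-connected spaces to spectral Lie
algebras over $k$, taking each $S^{n}$ to the free algebra on a class of degree
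$n-1$ and Whitehead products to brackets, if and only if $\pi_{0}k$ is a
$\Q$-algebra.
\end{TC}

The splitting of Hilton \cite{Hi} and Milnor \cite{Mn} has been extended to many
other homotopy theories: see \cite{BrH,DH,La,BlH}. Theorem B goes in the
opposite direction, and takes the splitting as its hypothesis. The result
closest to it in spirit is that of Blans and Heuts \cite{BlH}, who characterize
the spectral Lie operad among operads in spectra by a property which its
algebras share with pointed spaces.

\subsection{Notation and conventions}
\label{snac}
We use $\infty$-categories as in \cite{L1,L2}. Thus all limits, colimits and
fibers are homotopy invariant, and ``natural'' means coherently natural.
$\Ss_{\ast}$ denotes pointed spaces, and $\Ss_{N}$ the full subcategory of
$(N-1)$-connected ones, which is closed under colimits. $\W_{N}\subset\Ss_{N}$
is the full subcategory of finite wedges of spheres of dimensions $\geq N$, so
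$\W=\W_{1}$. The category of finite sets is $\Fin$, and $\D$ is the derived
$\infty$-category of $\Fp$. We write $\Fp[Y]\in\D$ for the chains on a space $Y$,
and $\tF[Y]$ for the reduced chains.

\subsection{Organization}
\label{sorg}
Section \ref{css} defines the hypotheses of Theorem B. In section \ref{cres} we
use resolutions by spheres to pass from wedges to products. Section \ref{cspl}
constructs a natural retraction on chains and converts it into a map of spaces,
which proves Theorem B (=Theorem \ref{tsplit}). Theorem A (=Theorem \ref{tcirc})
is proved in section \ref{crig}, and Theorem C (=Theorem \ref{tlie}) in section
\ref{clie}.

\section{Systems of spheres}
\label{css}

We begin by describing the homotopy theories to be compared with spaces.

\begin{defn}\label{dss}
Let $N\geq 1$. A \textit{system of spheres} in a pointed presentable
$\infty$-category $\C$ is a colimit-preserving functor $F:\Ss_{N}\to\C$ such
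that $FS^{N}$ is compact. For $c\in\C$ and $q\geq N$ we set
$\pi_{q}c:=[FS^{q},c]$.

We write $U:\C\to\Ss_{N}$ for the right adjoint of $F$, set $T:=UF$, and let
$\eta:\Id\to T$ be the unit. Then $\pi_{q}Uc=\pi_{q}c$, and
$\eta_{\#}:\pi_{q}Y\to\pi_{q}TY=\pi_{q}FY$ is given by applying $F$. The functor
$T$ is \textit{reduced}, that is, $T(\ast)\simeq\ast$. It preserves filtered
colimits, since each $FS^{q}$ is compact.
\end{defn}

\begin{example}\label{ess}
Any compact object $A\in\C$ defines a system of spheres by $FY:=Y\wedge A$, with
$\pi_{q}c=[\Sigma^{q}A,c]$. Other examples are localization at a set of primes,
and Quillen's functor.
\end{example}

From now until the end of section \ref{cspl} we assume that $N\geq 2$.

\begin{defn}\label{dlam}
Let $Z,W\in\W_{N}$, and denote the inclusions of their spheres in $Z\vee W$ by
$z_{i}$ and $w_{j}$, respectively. Let $\Lambda(Z,W)$ be the wedge which has one
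sphere for each iterated Whitehead product
$$
[z_{i_{1}},[z_{i_{2}},\dotsc,[z_{i_{r}},w_{j}]\dotsc]]\qquad(r\geq0),
$$
and let $\theta:\Lambda(Z,W)\to Z\vee W$ be given by these products. There are
only finitely many such spheres in each dimension.
\end{defn}

\begin{fact}\label{fgray}
The following is the basic step in the Hilton-Milnor theorem (see \cite{Mn,Gr}).
\begin{enumerate}
\item[(a)] For pointed spaces $Y$ and $W$, the fiber of the projection
$Y\vee W\to Y$ is naturally equivalent to $\Omega Y_{+}\wedge W$.
\item[(b)] For $Z,W\in\W_{N}$, the map $\theta$ lifts to an equivalence from
$\Lambda(Z,W)$ to the fiber of $Z\vee W\to Z$. Thus
$\pis(Z\vee W)\cong\pis Z\oplus\pis\Lambda(Z,W)$.
\end{enumerate}
Part (a) follows by pulling back the path fibration of $Y$ to the pushout
$Y\vee W$. For (b), the map
$\Omega\Lambda(Z,W)\times\Omega Z\to\Omega(Z\vee W)$ is an isomorphism in
homology. Indeed, all three loop homologies are tensor algebras, and the product
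displayed above has Hurewicz image $\pm z_{i_{1}}\dotsb z_{i_{r}}w_{j}$, plus
monomials in which $w_{j}$ stands further to the left.
\end{fact}

\begin{defn}\label{dhm}
A system of spheres $F$ \textit{preserves the Hilton-Milnor splitting} if, for
all $Z,W\in\W_{N}$, the inclusion of $Z$ and the map $\theta$ induce an
isomorphism
\begin{equation}\label{ehm}
\pis FZ\oplus\pis F\Lambda(Z,W)\ \xra{\ \cong\ }\ \pis F(Z\vee W).
\end{equation}
It is \textit{visible} at the prime $p$ if $\eta:S^{n}\to TS^{n}$ is non-zero on
$H_{n}(-;\Fp)$ for all $n\geq N$.
\end{defn}

By the Hurewicz theorem, $F$ is visible at $p$ whenever, for every $n$, one has
$\pi_{q}FS^{n}=0$ for $q<n$ and the identity is not divisible by $p$ in
$\pi_{n}FS^{n}$.

\begin{lemma}\label{lfib}
If $F$ preserves the Hilton-Milnor splitting, then for $Z,W\in\W_{N}$ the natural
map
$$
T\bigl(\Fib(Z\vee W\to Z)\bigr)\ \longrightarrow\ \Fib\bigl(T(Z\vee W)\to TZ\bigr)
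$$
is an equivalence.
\end{lemma}

\begin{proof}
Since $T(Z\vee W)\to TZ$ has a section, the homotopy groups of its fiber are the
kernel of $\pis F(Z\vee W)\to\pis FZ$. This homomorphism is the identity on the
first summand in \eqref{ehm} and zero on the second. So its kernel is
$\pis F\Lambda(Z,W)$, and the claim follows from Fact \ref{fgray}(b).
\end{proof}

\section{Resolutions by spheres}
\label{cres}

Our hypotheses say nothing about the value of $T$ on a product of spheres. We
therefore replace $T$ by its derived functor with respect to resolutions by
spheres. These are the resolutions of \cite{St,DKS,Bl}, but it is convenient to
allow any sifted indexing category, and to treat them by means of presheaves on
$\W_{N}$, as in \cite{Ps}.

\begin{defn}\label{dres}
A \textit{resolution by spheres} of $Y\in\Ss_{N}$ is a diagram $(E_{i})_{i\in I}$
of pointed spaces over $Y$, indexed by a sifted $\infty$-category, such that
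\begin{enumerate}
\item[(i)] each $E_{i}$ is equivalent to a (possibly infinite) wedge of spheres
of dimensions $\geq N$;
\item[(ii)] $\colim_{i}\Omega^{q}E_{i}\to\Omega^{q}Y$ is an equivalence for each
$q\geq N$.
\end{enumerate}
\end{defn}

\begin{defn}\label{dder}
If $H$ is a functor from $\W_{N}$ to a cocomplete $\infty$-category, we denote
its left Kan extension to $\Ss_{N}$ by $LH$:
$$
LH(Y):=\colim_{(W\to Y),\ W\in\W_{N}}H(W).
$$
The indexing category has finite coproducts, so it is sifted. In particular we
have $LT:\Ss_{N}\to\Ss_{N}$, and a natural map $LT\to T$.
\end{defn}

\begin{lemma}\label{lres}
The map $LT\to T$ is an equivalence on all wedges of spheres. For any resolution
by spheres $(E_{i})$ of $Y$, the resulting map $\colim_{i}TE_{i}\to LT(Y)$ is an
equivalence.
\end{lemma}

\begin{proof}
Let $\nu Y$ be the presheaf $\map_{\ast}(-,Y)$ on $\W_{N}$. Then
$LT=T_{!}\circ\nu$, where $T_{!}$ is the colimit-preserving extension of
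$T|_{\W_{N}}$ to presheaves. The functor $\nu$ preserves filtered colimits, hence
so does $LT$. As $LT$ and $T$ agree on finite wedges, they agree on all wedges.

By (ii), $\colim_{i}\nu E_{i}\to\nu Y$ is an equivalence at each sphere. Sifted
colimits of spaces commute with finite products, so it is an equivalence at each
finite wedge. Now apply $T_{!}$.
\end{proof}

\begin{prop}\label{pprod}
If $F$ preserves the Hilton-Milnor splitting, then for $Z\in\W_{N}$ and
$Y\in\Ss_{N}$ the projections induce an equivalence
$$
LT(Z\times Y)\ \simeq\ TZ\times LT(Y).
$$
\end{prop}

\begin{proof}
Let $\E$ be the $\infty$-category of retractive spaces $Z\to E\to Z$. The functor
$\Fib:\E\to\Ss_{\ast}$, which takes the fiber of the retraction, is right adjoint
to $W\mapsto Z\vee W$. Let $\E_{0}\subset\E$ be the full subcategory of the
objects $Z\vee W$ with $W\in\W_{N}$. Let $I$ be the $\infty$-category of maps
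$E\to Z\times Y$ in $\E$ with $E\in\E_{0}$. It has finite coproducts, so it is
sifted.

Every presheaf on $\E_{0}$ is the colimit of the representable presheaves over
it. Hence for each $E'\in\E_{0}$ we have
$$
\colim_{E\in I}\ \map_{\E}(E',E)\ \simeq\ \map_{\E}(E',Z\times Y).
$$
For $E'=Z\vee S^{q}$ this says that $\colim_{I}\Omega^{q}\Fib E\simeq\Omega^{q}Y$.
By Fact \ref{fgray}(b), the spaces $\Fib E$ thus form a resolution of $Y$ by
spheres. Moreover, the section gives a natural equivalence
$\Omega^{q}E\simeq\Omega^{q}Z\times\Omega^{q}\Fib E$. So the spaces $E$ themselves
form a resolution of $Z\times Y$ by spheres.

By Lemma \ref{lfib} we have fibration sequences $T(\Fib E)\to TE\to TZ$, natural
in $E\in I$, over a constant base. Colimits of spaces over a fixed base commute
with passage to the fiber. By Lemma \ref{lres} we obtain a fibration sequence
$$
LT(Y)\longrightarrow LT(Z\times Y)\longrightarrow TZ,
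$$
in which the first map is induced by the inclusion $Y\to Z\times Y$. The
projection onto $Y$ induces a left inverse for this map, and the result follows.
\end{proof}

\begin{cor}\label{cpow}
Under the same hypothesis, for each $W\in\W_{N}$ the projections give an
equivalence $LT(W^{S})\simeq(TW)^{S}$, natural in $S\in\Fin^{op}$.
\end{cor}

This follows by induction on the size of $S$. It applies in particular to the
identity functor of $\Ss_{N}$, so that $L\Id(W^{S})\simeq W^{S}$, compatibly with
$\eta$.

\section{The splitting theorem}
\label{cspl}

We first construct a retraction on chains. The idea is that $\Omega TZ$ acts on
the fiber of $T(Z\vee S^{b})\to TZ$, and that for large $b$ this fiber remembers
the chains of $\Omega Z$.

\begin{prop}\label{plin}
If $F$ preserves the Hilton-Milnor splitting and is visible at $p$, then
$$
(\Omega\eta)_{\ast}:\Fp[\Omega Z]\longrightarrow\Fp[\Omega TZ]
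$$
has a left inverse which is natural in $Z\in\W_{N}$.
\end{prop}

\begin{proof}
(a) A reduced functor $H:\Ss_{N}\to\Ss_{\ast}$ has natural maps
$\Sigma H(S^{b})\to H(S^{b+1})$, so we may set
$$
\partial H:=\colim_{b\geq N}\ \Sigma^{-b}\,\tF[H(S^{b})]\ \in\ \D.
$$
For a pointed space $B$, let $D(B):=\partial\bigl(T(B\wedge-)\bigr)$. The unit
induces a natural map $u:\tF[B]\to D(B)$. We claim that $u$ has a natural left
inverse.

By its definition, $D$ is the linearization of the reduced functor
$B\mapsto\Sigma^{-N}\tF[T(B\wedge S^{N})]$. It is therefore reduced and excisive
(\cite[Theorem 1.8]{Go}, \cite[\S6.1.1]{L2}). Since $\D$ is stable, $D$ preserves
finite colimits. It preserves filtered colimits because $T$ does, and hence it
preserves all colimits. Evaluation at $S^{0}$ is an equivalence from the
$\infty$-category of colimit-preserving functors $\Ss_{\ast}\to\D$ to $\D$. So it
is enough to find a left inverse for $u:\Fp\to D(S^{0})$. This map picks out the
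element of
$$
H_{0}D(S^{0})=\colim_{b}H_{b}(TS^{b};\Fp)
$$
which is represented at each stage by $\eta_{\ast}[S^{b}]$. The element is
non-zero, since $F$ is visible at $p$. As $\Fp$ is a field, the claim follows.

(b) For $Z\in\W_{N}$ and $W\in\Ss_{N}$, the unit of $Z\vee W$ factors naturally as
$$
Z\vee W\xra{\eta\vee1}TZ\vee W\longrightarrow T(Z\vee W).
$$
Here the second map is $T$ of the inclusion on the summand $TZ$, and is the
restriction of $\eta$ on the summand $W$. The map $W\to\ast$ projects this
sequence onto $Z\to TZ=TZ$. Taking fibers and using Fact \ref{fgray}(a), we get a
commutative square, natural in $Z$ and $W$:
$$
\begin{array}{ccc}
\Omega Z_{+}\wedge W & \xra{\ \Omega\eta_{+}\wedge1\ } & \Omega TZ_{+}\wedge W\\[1mm]
{\scriptstyle\eta}\big\downarrow & & \big\downarrow\\[1mm]
T(\Omega Z_{+}\wedge W) & \longrightarrow & \Fib\bigl(T(Z\vee W)\to TZ\bigr).
\end{array}
$$
By Lemma \ref{lfib}, the bottom map is an equivalence when $W$ is a sphere. All
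four corners are reduced functors of $W$. Applying $\partial$, we therefore obtain
a factorization of $u$ as
$$
\Fp[\Omega Z]\xra{(\Omega\eta)_{\ast}}\Fp[\Omega TZ]\longrightarrow D(\Omega Z_{+}),
$$
natural in $Z$. Composing the second map with the left inverse from (a) completes
the proof.
\end{proof}

A single retraction on chains says little about homotopy groups. The naturality
allows us to extend it to all Cartesian powers at once.

\begin{defn}\label{dls}
A map of spaces $j:G\to G'$ is \textit{linearly split} (at $p$) if the map
$\Fp[G^{S}]\to\Fp[(G')^{S}]$ has a left inverse which is natural in
$S\in\Fin^{op}$.
\end{defn}

\begin{cor}\label{cls}
Under the hypotheses of Proposition \ref{plin}, the map
$\Omega\eta:\Omega W\to\Omega TW$ is linearly split for every $W\in\W_{N}$.
\end{cor}

\begin{proof}
The functor $\Omega$ preserves sifted colimits of pointed connected spaces
\cite[\S5.2.6]{L2}, and hence so does $\Fp[\Omega-]$. The colimits in
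\S\ref{dder} are sifted. Applying $L$ to Proposition \ref{plin} thus gives a left
inverse for
$$
\Fp[\Omega L\Id(Y)]\longrightarrow\Fp[\Omega LT(Y)],
$$
natural in $Y\in\Ss_{N}$. Take $Y=W^{S}$, and use Corollary \ref{cpow}.
\end{proof}

To return from chains to spaces we use Anderson's cosimplicial model for a mapping
space (\cite{An}; see also \cite{Bo}). A related use of it, to distinguish homotopy
classes by linear invariants, is due to Podkorytov \cite{Po}.

\begin{defn}\label{dh}
For a finite simplicial set $K$ and a space $Y$, let
$$
h(K,Y):=H_{0}\bigl(\Tot\ \Fp[Y^{K_{\bullet}}]\bigr).
$$
This is contravariant in $K$, and it depends functorially on the diagram
$S\mapsto\Fp[Y^{S}]$ alone. Since $\Tot Y^{K_{\bullet}}=\map(K,Y)$, a free homotopy
class $v\in[K,Y]$ defines an element $\lra{v}\in h(K,Y)$, naturally in $K$ and $Y$.
\end{defn}

Recall that a space is \textit{$p$-finite} if it has finitely many components, each
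with finitely many non-trivial homotopy groups, all of which are finite $p$-groups.
Such spaces are closed under finite limits, and their mod $p$ homology is finite in
each degree.

\begin{lemma}\label{lem}
If $P$ is $p$-finite, the elements $\lra{v}$ for $v\in[K,P]$ form a basis of
$h(K,P)$.
\end{lemma}

\begin{proof}
The mod $p$ cochain functor $C^{\ast}$ takes pullbacks of $p$-finite spaces to
pushouts of $E_{\infty}$-algebras. This is the convergence of the Eilenberg-Moore
spectral sequence \cite{D1}, which applies because a finite $p$-group acts
nilpotently on any $\Fp$-vector space; see also \cite{Ma} and \cite[\S1.1]{L3}. Thus
$K\mapsto C^{\ast}\map(K,P)$ preserves finite colimits, so it agrees with the tensor
$K\otimes C^{\ast}P$ in $E_{\infty}$-algebras.

The tensor preserves all colimits in $K$, and geometric realizations of
$E_{\infty}$-algebras are computed on the underlying complexes. Hence
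$|C^{\ast}(P^{K_{\bullet}})|\to C^{\ast}\map(K,P)$ is an equivalence. All the spaces
here are $p$-finite, so on dualizing we find that
$\Fp[\map(K,P)]\to\Tot\Fp[P^{K_{\bullet}}]$ is an equivalence. Now take $H_{0}$.
\end{proof}

\begin{fact}\label{fsul}
Let $G$ be a connected nilpotent space of finite type. Its completion
$G^{\wedge}_{p}$ is the limit of a tower $(P_{s})_{s\geq0}$ of $p$-finite spaces, and
for any simplicial set $Y$ the map
$$
[Y,G^{\wedge}_{p}]\ \longrightarrow\ \lim_{K,s}\ [K,P_{s}]
$$
is bijective, where $K$ ranges over the finite subcomplexes of $Y$ (see
\cite[\S3]{Su} and \cite{BK}). The reason is that each $\map(K,P_{s})$ is $p$-finite,
and $\pi_{0}$ commutes with cofiltered limits of such spaces.
\end{fact}

\begin{prop}\label{pret}
Let $j:G\to G'$ be linearly split, with $G$ connected, nilpotent and of finite type.
Then the completion $c:G\to G^{\wedge}_{p}$ factors through $j$ up to homotopy.
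\end{prop}

\begin{proof}
Represent $j$ by an inclusion of simplicial sets. Let $c_{s}:G\to P_{s}$ be the
components of $c$. The splitting induces maps $\rho:h(K,G')\to h(K,G)$, natural in
$K$, with $\rho\circ j_{\ast}=1$.

For a finite subcomplex $K\subseteq G'$ write $K_{0}:=K\cap G$, and set
$$
A(K,s):=\{\,v\in[K,P_{s}]\ :\ v|_{K_{0}}=c_{s}|_{K_{0}}\ \text{in}\ [K_{0},P_{s}]\,\}.
$$
This set is finite, and we claim it is not empty. Let $i:K\to G'$ and
$i_{0}:K_{0}\to G$ be the inclusions, and consider
$\xi:=(c_{s})_{\ast}\,\rho\lra{i}\in h(K,P_{s})$. Its restriction to $K_{0}$ is
$$
(c_{s})_{\ast}\,\rho\,j_{\ast}\lra{i_{0}}\ =\ \lra{c_{s}|_{K_{0}}}.
$$
By Lemma \ref{lem} we may write $\xi=\sum a_{v}\lra{v}$, so that
$\sum a_{v}\lra{v|_{K_{0}}}=\lra{c_{s}|_{K_{0}}}$. By the same lemma for $K_{0}$, at
least one of the classes $v$ restricts to $c_{s}|_{K_{0}}$. This proves the claim.

The sets $A(K,s)$ thus form a cofiltered system of non-empty finite sets, and their
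limit is non-empty. By Fact \ref{fsul}, an element of the limit determines a map
$r:G'\to G^{\wedge}_{p}$. The maps $r\circ j$ and $c$ have the same class in
$[K_{0},P_{s}]$ for every finite $K_{0}\subseteq G$ and every $s$. By Fact \ref{fsul}
again, they are homotopic.
\end{proof}

\begin{thm}\label{tsplit}
Let $F$ be a system of spheres which preserves the Hilton-Milnor splitting and is
visible at $p$. For every $W\in\W_{N}$, the completion map factors up to homotopy as
$$
\Omega W\xra{\ \Omega\eta\ }\Omega TW\longrightarrow(\Omega W)^{\wedge}_{p}.
$$
Consequently $\eta_{\#}:\pi_{q}W\to\pi_{q}FW$ is split injective on the $p$-torsion
subgroup, and induces an injection $\pi_{q}W\otimes\Fp\to\pi_{q}FW\otimes\Fp$.
\end{thm}

\begin{proof}
The space $\Omega W$ is a connected $H$-space of finite type, so the factorization
follows from Corollary \ref{cls} and Proposition \ref{pret}. It shows that the
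canonical map $\pi_{q}W\to\pi_{q}W\otimes\Z_{p}$ factors through $\eta_{\#}$. Since
$\pi_{q}W$ is finitely generated, this canonical map is split injective on
$p$-torsion, and is an isomorphism modulo $p$.
\end{proof}

\section{Rigidity}
\label{crig}

We can now show that the primary operations determine the higher ones. Fix a proper
subring $R\subset\Q$; the main cases are $R=\Z$ and $R=\Z_{(p)}$.

\begin{defn}\label{dprim}
We call a connected space \textit{$R$-local} if its homotopy groups in degrees $\geq2$
are $R$-modules. The corresponding localization $Y\to Y_{R}$ leaves $\pi_{1}$ unchanged,
and tensors the higher homotopy groups with $R$. Let $\Pi_{N,R}$ be the category with
the objects of $\W_{N}$ and with morphism sets $[W_{R},W'_{R}]=[W,W'_{R}]$. Thus
$\Pi=\Pi_{1,\Z}$.

For a system of spheres $F:\Ss_{N}\to\C$, let $\Pi_{F}$ have the same objects, with
morphism sets $[FW,FW']$. A \textit{primary isomorphism} is an isomorphism of categories
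$\varphi:\Pi_{N,R}\to\Pi_{F}$ which is the identity on objects, and which agrees with $F$
on the inclusions of wedge summands and on the Whitehead products
$S^{a+b-1}\to S^{a}\vee S^{b}$.
\end{defn}

\begin{remark}\label{radd}
A primary isomorphism preserves wedges and zero maps, and it agrees with $F$ on all
iterated Whitehead products of inclusions. For $q\geq2$ it also agrees with $F$ on the
pinch map of $S^{q}$. This is because the pinch map is the only element of
$\pi_{q}(S^{q}\vee S^{q})\otimes R$ both of whose projections are the identity. Thus
$\varphi:\pi_{q}W\otimes R\to\pi_{q}FW$ is an isomorphism of groups.

No other relation between $\varphi$ and $F$ is assumed. For all we know at this point,
$F$ might vanish on most torsion classes.
\end{remark}

\begin{thm}\label{trig}
For a system of spheres $F:\Ss_{N}\to\C$ with $N\geq2$, the following are equivalent:
\begin{enumerate}
\item[(a)] There is a primary isomorphism $\Pi_{N,R}\cong\Pi_{F}$.
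\item[(b)] $F$ preserves the Hilton-Milnor splitting; the groups $\pi_{q}FW$ and
$\pi_{q}W\otimes R$ are abstractly isomorphic for all $q\geq N$ and $W\in\W_{N}$; and each
$\pi_{n}FS^{n}$ is generated over $R$ by the identity.
\item[(c)] $\eta:W\to TW$ is an $R$-localization for every $W\in\W_{N}$.
\end{enumerate}
When they hold, $FW\simeq F(W_{R})$, and $F$ is fully faithful on the $\infty$-category
of the spaces $W_{R}$, for $W\in\W_{N}$.
\end{thm}

\begin{proof}
(a)$\Rightarrow$(b). The second and third conditions follow from \S\ref{radd}. On each
finite subwedge of $\Lambda(Z,W)$, the functors $\varphi$ and $F$ agree on the restriction
of $\theta$. Passing to the colimit over these subwedges, we see that $\varphi$ identifies
\eqref{ehm} with the isomorphism of Fact \ref{fgray}(b), tensored with $R$.

(b)$\Rightarrow$(c). The space $TS^{n}$ is $(n-1)$-connected, and $\pi_{n}TS^{n}\cong R$ is
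generated by $\eta$. So $F$ is visible at every prime $p$ which is not invertible in $R$.
Consider
$$
\eta_{\#}:\pi_{q}W\otimes R\longrightarrow\pi_{q}FW.
$$
This is a map between isomorphic finitely generated $R$-modules. By Theorem \ref{tsplit} it
is injective modulo each such $p$, and hence bijective modulo each such $p$. As $R\neq\Q$,
these primes generate all the maximal ideals of $R$, so $\eta_{\#}$ is surjective by
Nakayama's lemma. A surjection between isomorphic finitely generated $R$-modules is an
isomorphism.

Now assume (c), and let $\ell$ be a prime which is invertible in $R$. Precomposition with
$F$ of the degree $\ell$ map of $S^{q}$ is multiplication by $\ell$ on $\pi_{q}FW$, which is
bijective for all $W$. By Yoneda's lemma in $\Pi_{F}$, this self-map of $FS^{q}$ is an
equivalence. Thus $Uc$ is $R$-local for every $c\in\C$, and by adjunction
$FY\simeq F(Y_{R})$ for every $Y$. It follows from (c) that $\eta:W_{R}\to T(W_{R})$ is an
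equivalence. This proves the last assertion, and (a) follows with $\varphi=F$.
\end{proof}

If the circle is included among the spheres, the functor $F$ need not be given in advance.

\begin{defn}\label{dcirc}
Let $X$ be an object in a pointed $\infty$-category $\C_{0}$ with finite colimits. For
$W=\bigvee S^{n_{i}}\in\W$ set $X(W):=\bigvee\Sigma^{n_{i}-1}X$. Let
$\W_{X}\subset\C_{0}$ be the full subcategory of these objects, and let $\Pi_{X}$ have the
objects of $\W$ and morphism sets $[X(W),X(W')]$.

Suppose that $\varphi:\Pi_{1,R}\to\Pi_{X}$ is an isomorphism which is the identity on objects
and preserves the inclusions of wedge summands. It carries the cogroup structure of $S^{1}$ to
one on $X$, so $\map(X,c)$ is an $H$-group for each $c\in\C_{0}$. Its Samelson products define
\textit{Whitehead products} on the groups
$$
[\Sigma^{n-1}X,c]=\pi_{n-1}\map(X,c),
$$
by the formula which expresses the Whitehead products of a space through the Samelson products
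of its loop space. We call $\varphi$ a \textit{primary isomorphism} if, for all $a,b\geq1$, it
takes the Whitehead product of the two inclusions in $S^{a}\vee S^{b}$ to the Whitehead product
of the two inclusions in $X(S^{a}\vee S^{b})$.
\end{defn}

\begin{thm}\label{tcirc}
If there is a primary isomorphism $\Pi_{1,R}\cong\Pi_{X}$, then $\W_{X}$ is equivalent to the
$\infty$-category of the spaces $W_{R}$ $(W\in\W)$, by an equivalence taking $X(W)$ to $W_{R}$.
\end{thm}

\begin{proof}
(a) We first construct a system of spheres. Replace $\C_{0}$ by the full subcategory generated
by $X$ under finite colimits, and let $\C$ be its Ind-completion. Then $\C$ is pointed and
presentable, $X$ is compact in it, and $\W_{X}$ is unchanged.

If $Z$ is a finite wedge of circles, then $\map(X,X(Z))$ is an $H$-group whose $i$-th homotopy
group is $\pi_{i+1}Z\otimes R=0$ for $i\geq1$. It is therefore discrete. So the objects $X(Z)$
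span an ordinary category inside $\C$, and $\varphi$ defines a functor from finite wedges of
circles to $\C$ which preserves finite coproducts. By Kan's description of connected spaces as
simplicial groups \cite{Ka}, $\Ss_{1}$ is freely generated under sifted colimits by the finite
wedges of circles. Our functor thus extends to a colimit-preserving functor $F:\Ss_{1}\to\C$
(see \cite[\S\S5.5.8--5.5.9]{L1}), and $FW\simeq X(W)$.

By construction, $F$ and $\varphi$ agree on maps between wedges of circles. Hence
$\Omega Uc\simeq\map(X,c)$ as $H$-groups, and the Whitehead products of \S\ref{dcirc} are those
of the space $Uc$. This means that $\varphi$ is a primary isomorphism for $F$, in the sense of
\S\ref{dprim}.

(b) We claim that $\eta:W\to TW$ is an $R$-localization for each $W\in\W$. Write $W=Z\vee W'$,
where $Z$ is a wedge of circles and $W'\in\W_{2}$. On $\pi_{1}W=\pi_{1}Z$ the map $\eta_{\#}$
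agrees with $\varphi$, so it is an isomorphism.

Let $q\geq2$. Theorem \ref{trig} applies to the restriction of $F$ to $\Ss_{2}$. It shows that
$\eta_{\#}:\pi_{q}V\otimes R\to\pi_{q}FV$ is an isomorphism for $V\in\W_{2}$, and hence for all
simply connected wedges of spheres. One such wedge is the universal cover
$\widetilde W\simeq\bigvee_{g\in\pi_{1}Z}W'$. The components of the covering map $\kappa$ are the
classes
$$
g\cdot w_{j}=w_{j}\pm[g,w_{j}],
$$
where the $w_{j}$ are the inclusions of the spheres of $W'$. On these classes $F$ and $\varphi$
agree. Passing to the colimit over finite subwedges, we see that $\varphi$ identifies
$(F\kappa)_{\#}:\pi_{q}F\widetilde W\to\pi_{q}FW$ with the isomorphism $\kappa_{\#}\otimes R$. The
claim now follows from the naturality of $\eta$.

(c) As at the end of the proof of Theorem \ref{trig}, the claim implies that $F$ is fully faithful
on the spaces $W_{R}$, and that $F(W_{R})\simeq FW\simeq X(W)$.
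\end{proof}

\begin{remark}\label{rhho}
Identify $\Pi_{1,R}$ with $\Pi_{X}$ by means of $F$. Then a diagram of wedges of spheres can be
rectified in $\C_{0}$ exactly when it can be rectified in spaces, and every Toda bracket of maps
between them, of any length, is the same set in both theories. Moreover, the $\Pi$-algebra of any
object $c\in\C_{0}$ is realized by a space, namely $Uc$.

This identification may differ from $\varphi$ by an automorphism of $\Pi_{1,R}$ fixing the Whitehead
products. The ambiguity is inherent in the hypothesis, since $\varphi$ can be composed with any such
automorphism. We do not know whether non-trivial ones exist.
\end{remark}

To pass from wedges of spheres to all spaces, we need resolutions by spheres to behave in $\C$ as
they do in topology.

\begin{cor}\label{crec}
Let $F:\Ss_{N}\to\C$ be a system of spheres for which $\eta$ is an $R$-localization on $\W_{N}$, as
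in Theorem \ref{trig} or the proof of Theorem \ref{tcirc}. Assume that
\begin{enumerate}
\item[(i)] a map in $\C$ which induces an isomorphism on $\pis$ is an equivalence;
\item[(ii)] if $E_{\bullet}$ is a simplicial object of $\C$ whose terms are wedges of spheres, and
the simplicial groups $\pi_{q}E_{\bullet}$ have no homotopy in positive degrees, then the natural map
$\pi_{0}(\pi_{q}E_{\bullet})\to\pi_{q}|E_{\bullet}|$ is an isomorphism for all $q$.
\end{enumerate}
Then $F$ is an equivalence from the $R$-local spaces in $\Ss_{N}$ to $\C$.
\end{cor}

\begin{proof}
Given $Y\in\Ss_{N}$, apply Stover's construction \cite[\S2]{St}, using only spheres of dimensions
$\geq N$. It yields a simplicial wedge of spheres $W_{\bullet}$ with $|W_{\bullet}|\simeq Y$, such
that each $\pi_{q}W_{\bullet}\to\pi_{q}Y$ is acyclic. Then $FY\simeq|FW_{\bullet}|$. Since $T$
preserves filtered colimits, $\eta$ is an $R$-localization on each $W_{n}$. By (ii), it is therefore
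an $R$-localization on $Y$.

As before, $U$ takes values in $R$-local spaces. So $F$ and $U$ restrict to an adjunction whose unit
is an equivalence, and whose right adjoint is conservative by (i). Such an adjunction is an
equivalence.
\end{proof}

\begin{remark}\label{rsharp}
Three examples indicate the limits of these results.

(a) \textit{There is no stable analogue.} Regard the ring of stable stems as a differential graded
ring with zero differential. The finitely generated free modules over it have the same homotopy
category as the finite wedges of sphere spectra. But all their triple Massey products contain zero,
whereas the Toda bracket $\lra{2,\eta,2}$ on the stable Hopf map does not.

(b) \textit{Theorem \ref{trig} does not follow from the algebra of $\Pi$ alone.} Let $p\geq5$. By
Hilton's theorem, the iterated Whitehead products of the inclusions span a complement to the torsion
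in $\pis W\otimes\Z_{(p)}$, for $W\in\W_{2}$. Projection onto this complement is an endofunctor of
$\Pi_{2,\Z_{(p)}}$ which preserves wedges and Whitehead products, and kills all torsion. By Theorem
\ref{trig} it is never of the form $\varphi^{-1}\circ F$.

(c) \textit{Condition (ii) of Corollary \ref{crec} cannot be omitted.} Let $A$ be a finite acyclic
complex which is not contractible, and let $F$ be $A$-nullification of connected spaces. Wedges of
spheres are $A$-null, since this is true both of simply connected spaces and of wedges of circles. So
all the other hypotheses hold with $R=\Z$, but $FA$ is a point.
\end{remark}

\section{Lie models}
\label{clie}

In an algebraic model for homotopy theory, the space of maps out of a free object is usually an
infinite loop space. We show that this is incompatible with the hypotheses of Theorem \ref{tsplit}.
We need the following consequence of Miller's theorem \cite{Mi}.

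\begin{fact}[McGibbon \cite{Mc}]\label{fmc}
If $E$ is a connected infinite loop space with torsion fundamental group, and $Y$ is a finite
nilpotent complex, then the space of pointed maps from $E$ to the profinite completion of $Y$ is
weakly contractible.
\end{fact}

\begin{prop}\label{pinf}
Let $F:\Ss_{N}\to\C$ $(N\geq2)$ preserve the Hilton-Milnor splitting and be visible at some prime $p$.
Then $\Omega^{m}TS^{n}$ is not an infinite loop space, for any $m\geq1$ and $n\geq N$.
\end{prop}

\begin{proof}
Suppose it is, and let $E$ be the universal cover of its base-point component. By Theorem
\ref{tsplit}, the map $\Omega^{m}S^{n}\to\Omega^{m}((S^{n})^{\wedge}_{p})$ factors through
$\Omega^{m}TS^{n}$. The space $(S^{n})^{\wedge}_{p}$ is a factor of the profinite completion of $S^{n}$,
so by Fact \ref{fmc} every pointed map $E\to\Omega^{m}((S^{n})^{\wedge}_{p})$ is null. Hence
$\pi_{q}S^{n}\to\pi_{q}S^{n}\otimes\Z_{p}$ is zero for all $q\geq m+2$. This is impossible, since
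$\pis S^{n}$ has $p$-torsion in infinitely many degrees \cite{MN}.
\end{proof}

\begin{defn}\label{dlie}
Let $\mathbf L$ be the spectral Lie operad (see \cite{Ch} and \cite[\S5]{He2}), shifted so that the
bracket has degree $0$. Then $\mathbf L(r)$ is a wedge of $(r-1)!$ copies of the sphere spectrum, and
$\pi_{0}\mathbf L$ is the classical Lie operad. For a connective commutative ring spectrum $k$, let
$\Lie_{k}$ be the $\infty$-category of $\mathbf L$-algebras in $k$-modules. The free algebra on a module
$V$ is
$$
\Free(V)=\bigoplus_{r\geq1}\bigl(\mathbf L(r)\otimes V^{\otimes r}\bigr)_{h\Sigma_{r}}.
$$
A \textit{Quillen functor} over $k$ is a colimit-preserving functor $F:\Ss_{N}\to\Lie_{k}$, together with
equivalences $FS^{n}\simeq\Free(\Sigma^{n-1}k)$ for $n\geq N$, under which each Whitehead product
$S^{a+b-1}\to S^{a}\vee S^{b}$ is taken to the bracket of the two generators, up to sign.
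\end{defn}

Lie algebras have a splitting of their own, which is Lazard's elimination theorem. Its spectral form is
essentially known (compare \cite{BrH,BlH}); we include the short proof.

\begin{lemma}\label{llaz}
For $k$-modules $V$ and $V'$, the iterated brackets $V^{\otimes r}\otimes V'\to\Free(V\oplus V')$ and the
inclusion of $V$ induce an equivalence of $k$-modules
$$
\Free(V)\ \oplus\ \Free\Bigl(\bigoplus_{r\geq0}V^{\otimes r}\otimes V'\Bigr)\ \xra{\ \simeq\ }\
\Free(V\oplus V').
$$
\end{lemma}

\begin{proof}
On each side, the part of degree $a$ in $V$ and degree $b$ in $V'$ has the form
$(M\otimes V^{\otimes a}\otimes V'^{\otimes b})_{h(\Sigma_{a}\times\Sigma_{b})}$, where the underlying
spectrum of $M$ is a finite wedge of $0$-spheres. The map is defined by composition in $\mathbf L$, so it
is induced by an equivariant map between these coefficient spectra. It suffices to check that the latter
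is an isomorphism on $\pi_{0}$. There it is the multilinear part of the elimination theorem for the free
Lie ring on $a+b$ generators \cite[II, \S2.9]{Bk}.
\end{proof}

\begin{thm}\label{tlie}
Let $N\geq2$. A Quillen functor $\Ss_{N}\to\Lie_{k}$ exists if and only if $\pi_{0}k$ is a $\Q$-algebra.
\end{thm}

\begin{proof}
If $\pi_{0}k$ is a $\Q$-algebra, extend scalars in the functor of \cite{Q}.

Conversely, let $F$ be a Quillen functor. It is a system of spheres, and $\pi_{q}c$ in the sense of
\S\ref{dss} is the $(q-1)$-st homotopy group of the module underlying $c$. The two group structures agree:
for $q\geq2$ all brackets in a free algebra on classes of degree $q-1$ lie in higher degrees, so
$\Free(\Sigma^{q-1}k)$ has only one counital comultiplication.

Given $Z,W\in\W_{N}$, write $FZ=\Free(V)$ and $FW=\Free(V')$, with $V$ and $V'$ free modules. Then
$F\Lambda(Z,W)$ is the free algebra on $\bigoplus_{r}V^{\otimes r}\otimes V'$, and $F\theta$ takes its
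generators to the corresponding iterated brackets, up to sign. By Lemma \ref{llaz}, $F$ preserves the
Hilton-Milnor splitting.

Furthermore, $TS^{n}$ is $(n-1)$-connected and $\pi_{n}TS^{n}=\pi_{0}k$, with $\eta$ corresponding to $1$.
So $F$ is visible at every prime which is not invertible in $\pi_{0}k$. On the other hand,
$$
\Omega^{N}TS^{n}\ \simeq\ \map_{\Lie_{k}}\bigl(\Free(\Sigma^{N-1}k),FS^{n}\bigr)\ \simeq\
\Omega^{\infty}\Sigma^{1-N}FS^{n}
$$
is an infinite loop space. By Proposition \ref{pinf}, every prime is invertible in $\pi_{0}k$.
\end{proof}

\begin{remark}\label{rlie}
Colimit-preserving functors which take spheres to free Lie algebras do exist over every $k$: one example is
$Y\mapsto\Free(\Sigma^{-1}k\otimes\Sigma^{\infty}Y)$. It kills all Whitehead products, and for $k=H\Z$ it
kills $\pi_{q}S^{n}$ for all $q>n$. Thus in Theorem \ref{tsplit} it is not enough for $\C$ to have a
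splitting of Hilton-Milnor type. The splitting must be given by the Whitehead products which come from
topology, and these bring all the homotopy groups of spheres with them.
\end{remark}

\end{document}
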